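\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\F}{\mathbb F}
\newcommand{\R}{\mathbb R}\newcommand{\A}{\mathbb A}\newcommand{\X}{\mathbb X}
\newcommand{\bP}{\mathbb P}\newcommand{\V}{\mathbf V}\newcommand{\bD}{\mathbf D}
\newcommand{\cO}{\mathcal O}\newcommand{\cS}{\mathcal S}\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}\newcommand{\cK}{\mathcal K}\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}\newcommand{\cM}{\mathcal M}
\newcommand{\fm}{\mathfrak m}\newcommand{\fF}{\mathfrak F}
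\newcommand{\GL}{\mathrm{GL}}\newcommand{\SL}{\mathrm{SL}}\newcommand{\JL}{\mathrm{JL}}
\newcommand{\WQ}{W_{\Q_p}}\newcommand{\RG}{R\Gamma}\newcommand{\tmu}{\widetilde\mu}
\newcommand{\smatr}[4]{\bigl(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\bigr)}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\cInd}{c-Ind}\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Spa}{Spa}\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\res}{res}

\begin{document}

\title[$p$-adic Jacquet--Langlands and the Weil representation]{On the $p$-adic Jacquet--Langlands correspondence over $\Q_p$ and the Weil representation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $D$ be the quaternion division algebra over $\Q_p$, with $p\geq5$. We construct a $p$-adic Weil representation of $\GL_2(\Q_p)\times\GL_2(\Q_p)\times D^\times$ whose image under Colmez's functor is the cohomology of the Lubin--Tate tower. We prove that the $p$-adic Jacquet--Langlands correspondence is the resulting theta correspondence, and that it is injective on absolutely irreducible Galois representations.
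\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Fix a prime $p\geq5$. Write $G=\GL_2(\Q_p)$, and write $D$ for the quaternion division algebra over $\Q_p$. Coefficients are taken in a large finite extension $E$ of $\Q_p$.

From the Lubin--Tate tower, Scholze \cite{Sc} obtains functors $\cS^i$ which turn admissible representations of $G$ into admissible representations of $D^\times$ with a commuting action of the Galois group $G_{\Q_p}$. Let $\rho:G_{\Q_p}\to\GL_2(E)$ be continuous and absolutely irreducible, and let $\Pi(\rho)$ be Colmez's Banach space representation \cite{Co}. The $p$-adic Jacquet--Langlands correspondence sends $\rho$ to
\[\JL(\rho):=\Hom_{G_{\Q_p}}\big(\rho(-1),\cS^1(\Pi(\rho))\big).\]

Most of what is known about $\JL(\rho)$ comes from Shimura curves. Finite length was proved under a condition on the Hodge--Tate--Sen weights in \cite{DPS}, and for residually generic $\rho$ of global origin by Hu and Wang \cite{HW}. Liu and Wang \cite{LW} removed the global hypothesis by patching, and showed that $\cS^1(\Pi(\rho))$ is isotypic for $G_{\Q_p}$. Tang \cite{Ta} computed the self-extensions of the generic mod $p$ analogue. These results leave aside two basic features of the classical correspondence: it is injective, and it can be constructed from the Weil representation \cite{JL,Sh}.
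\medskip

\textbf{Question}. Does $\JL(\rho)$ determine $\rho$? Is it a theta lift of $\Pi(\rho)$?
\medskip

The classical arguments do not carry over. Injectivity is classically read off from characters, and the classical theta lift to $D^\times$ only sees the discrete series. In this paper we answer both questions affirmatively, with no hypothesis on the reduction of $\rho$.

Let $\cV=\Spf W(\F_{p^2}[\![x^{1/p^\infty}]\!])$ be the universal cover of a supersingular $p$-divisible group. Our Schwartz space $S$ is the top local cohomology of $\cV^2$ at the origin. The groups $G$ and $D^\times$ act on $\cV^2$, hence on $S$. Since $\cV$ is self-dual, $S$ has a partial Fourier transform, and this produces a second action of $\SL_2(\Q_p)$ commuting with the first. Let $\Pi$ be an admissible unitary Banach space representation of $G$. Taking homology of the first $\SL_2(\Q_p)$ in $S\otimes\Pi$ gives a Banach space representation $\Theta(\Pi)$ of $G\times D^\times$ (Definition \ref{def:theta}). No \'etale cohomology and no Galois group enters its definition.

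\begin{theorem}\label{thm:intro-main}
Let $\rho,\rho':G_{\Q_p}\to\GL_2(E)$ be continuous and absolutely irreducible.
\begin{itemize}
\item[(i)] There is an isomorphism of representations of $G\times D^\times$
\[\Theta(\Pi(\rho))\cong\Pi(\rho(-1))\,\widehat\otimes\,\JL(\rho).\]
\item[(ii)] If $\rho'\not\cong\rho$, then $\Hom^{\rm cont}_{D^\times}(\JL(\rho'),\JL(\rho))=0$. As $\JL(\rho)\neq0$, it determines $\rho$.
\item[(iii)] If $\rho'\not\cong\rho$ and $\det\rho'=\det\rho$, then $\Ext^i(\JL(\rho'),\JL(\rho))$, taken with fixed central character, vanishes for $i\neq2$ and is one-dimensional for $i=2$.
\end{itemize}
\end{theorem}

\begin{remark}
The proof uses neither automorphic forms nor local-global compatibility. It includes a local proof of the isomorphism $\cS^1(\Pi(\rho))\cong\rho(-1)\otimes\JL(\rho)$ of \cite[Cor.~1.4]{LW}, and shows that $\cS^2(\Pi(\rho))=0$ (Theorem \ref{thm:typic}). We do not address the irreducibility of $\JL(\rho)$ or the image of the correspondence.
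\end{remark}

Part (i) rests on a description of the cohomology of the whole tower. Let $M_\infty$ be the Lubin--Tate space at infinite level over $\mathbb C_p$. From $S/p^n$ we induce a smooth representation $\cW_n$ of $G\times G\times D^\times$. Colmez's functor $\V$ has a natural extension to all smooth representations (\S\ref{sec:colmez}), and we apply it to the second copy of $G$.

\begin{theorem}\label{thm:intro-LT}
There is an isomorphism, equivariant for $G$, $D^\times$ and the Weil group,
\[H^1_c\big(M_\infty/p^{\Z},W_n(\F_{p^2})\big)\cong\V(\cW_n).\]
\end{theorem}

Thus the Galois action on the cohomology of the tower is the trace of an action of a second copy of $G$, which does not act on $M_\infty$.

Let us sketch the rest of the argument. Following the doubling method of Rallis \cite{Ra}, we compute the cohomology of $D^\times/\Q_p^\times$ with coefficients in $\cS^1(\Pi)\widehat\otimes\cS^1(\Pi')$. This amounts to dividing $\cV^4$ by the group of elements of norm one in $D$. Away from a diagonal locus, the quotient is open in a Pl\"ucker quadric. The boundary contributes $\V(\Pi)\otimes\V(\Pi')$, up to twist. The quadric has a reflection which exchanges the two Galois actions, so it contributes nothing when these actions are of different types. This is Theorem \ref{thm:doubling}, the main technical result. We apply it twice. Taking for $\Pi'$ a large representation in other blocks identifies the Galois action on $\cS^1(\Pi)$. Taking $\Pi'$ irreducible and using the duality theorem of Hansen and Mann \cite{HM} gives (ii) and (iii).

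Several ingredients are borrowed. The equation of $M_\infty$ inside $\cV^2$ is due to Weinstein and Scholze--Weinstein \cite{SW}. The uniqueness argument for the Fourier transform is the one for Mumford's theta groups \cite{Mu}; an $\ell$-adic Fourier transform on such spaces is studied in \cite{ALB}. The reflection of the quadric expresses the commutativity of Hecke modifications at two points, as in \cite{FS}, and \S\ref{sec:F} replaces Drinfeld's lemma.

Section \ref{sec:weil} constructs the Weil representation, and Section \ref{sec:LT} proves Theorem \ref{thm:intro-LT}. Section \ref{sec:doubling} contains the doubling computation. Theorem \ref{thm:intro-main} is proved in Section \ref{sec:main}.

\subsection{Notation}
Put $q=p^2$ and $k=\F_q$. The ring of integers $\cO$ of $E$ contains $W(k)$; it has uniformizer $\varpi$ and residue field $\F$. We enlarge $E$ when convenient. Smooth representations are on $p$-power torsion modules. For a compatible system $M=(M_n)$ of flat $W_n(k)$-modules and a torsion module $X$, we put $M\otimes X=\varinjlim M_n\otimes X[p^n]$.

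We write $X\approx0$ if a power of $p$ kills $X$. An \emph{isogeny} is a map with kernel and cokernel $\approx0$, and $\approx$ also denotes isomorphism up to isogeny. A bounded complex is $\approx0$ if its cohomology is; its identity map is then killed by a power of $p$. We put $X\odot X'=\Tor_1^{\cO}(X,X')$ for modules and $X\odot X'=X\otimes^L_{\cO}X'[-1]$ for complexes. These agree if one factor is divisible.

To a unitary Banach space representation $\Pi$ with unit ball $\Pi^\circ$ we attach $\pi=\Pi/\Pi^\circ$, so that $\Pi=\Hom(E/\cO,\pi)[1/p]$ and $\odot$ corresponds to $\widehat\otimes$. By definition $\cS^i(\Pi)=\Hom(E/\cO,\cS^i(\pi))[1/p]$. An admissible smooth representation is isogenous to its maximal divisible submodule.

Let $U\subset P\subset B\subset G$ be the groups $\smatr1*01$, $\smatr**01$, $\smatr**0*$. Put $G^1=\SL_2(\Q_p)$, $B^1=B\cap G^1$ and $D^1=\ker\Nrd$. Let $Z\cong\Q_p^\times$ be the centre of $G$ or of $D^\times$. Let $\WQ$ be the Weil group and $\mathrm{rec}:\WQ\to\Q_p^\times$ the reciprocity map, sending geometric Frobenius elements to uniformizers. The cyclotomic character is then $\varepsilon(a)=a|a|$, and $(-1)$ denotes the twist by $\varepsilon^{-1}$ or $\varepsilon^{-1}\circ\det$. The central character of $\Pi(\rho)$ is $\varepsilon^{-1}\det\rho$.

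\section{The Weil representation}\label{sec:weil}

\subsection{Schwartz spaces}
Choose a supersingular elliptic curve over $k$ whose $q$-Frobenius is $p$, lift it to $W(k)$, and let $\X$ be the formal group of the lift. A coordinate $x$ on $\X$ satisfies $[p](x)\equiv x^q \bmod p$. On $W(k)$-algebras in which $p$ is nilpotent, consider
\[\cV=\varprojlim_p\X=\Spf W(k[\![x^{1/p^\infty}]\!]),\qquad \tmu=\varprojlim_p\mu_{p^\infty}=\Spf W(k[\![t^{1/p^\infty}]\!]).\]
These are $\Q_p$-vector spaces, written additively. They only depend on the special fibres \cite[\S3.1]{SW}, so $D$ acts on $\cV$. Let $T\subset\cV$ be the Tate module. The Weil pairing extends to an alternating $\Q_p$-bilinear map $\delta:\cV\times\cV\to\tmu$ with $\delta(dv,dw)=\Nrd(d)\delta(v,w)$. Let $\langle v,w\rangle$ be the image of $\delta(v,w)$ in $\mu_{p^\infty}$. As a function on $\cV^2$ it is the pullback of the Teichm\"uller element $[1+t]$.

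Let $\mathcal U$ be a product of $r$ copies of $\cV$ or of $\tmu$, with special fibre $\Spf A$. We put
\[S_n(\mathcal U):=H^r_{\fm_A}(W_n(A)),\]
the local cohomology with respect to the Teichm\"uller lifts of the coordinates. These modules form a compatible flat system $S(\mathcal U)$, and $S_n(\cV^r)=S_n(\cV)^{\otimes r}$. The group $\GL_r(D)$, resp.\ $\GL_r(\Q_p)$, acts continuously on $A$, hence smoothly on $S_n(\mathcal U)$.

For $\tmu$, Mahler's theorem gives an isomorphism
\begin{equation}\label{eq:mahler}
S_n(\tmu^r)\cong C_c^\infty(\Q_p^r,W_n(k)),\qquad \hat f(\xi)=\res\Big(f\prod_i[1+t_i]^{\xi_i}\,d\log[1+t_i]\Big).
\end{equation}
Multiplication by $[1+t_i]^b$ becomes translation of $\xi_i$ by $b$. Regard $\xi$ as a linear form on $\tmu^r$. Then for $\gamma\in\GL_r(\Q_p)$ we have
\begin{equation}\label{eq:mahler2}
\widehat{f\circ\gamma}(\xi)=\varepsilon(\det\gamma)^{-1}\hat f(\xi\circ\gamma^{-1}).
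\end{equation}
For $\gamma\in\GL_r(\Z_p)$ this is the invariance of the residue. For multiplication by $p$ in one variable it holds because pullback multiplies both the residue and $d\log$ by $p$.

\subsection{The Fourier transform}
The group $D^\times$ acts on $S_n(\cV)$ by $(df)(v)=f(d^{-1}v)$. For a $W_n(k)$-algebra $R$ and $u\in\cV(R)$, define operators on $S_n(\cV)\otimes R$ by
\[(\tau_uf)(v)=f(v+u),\qquad (m_uf)(v)=\langle u,v\rangle f(v).\]

\begin{proposition}\label{prop:fourier}
There are involutions $\fF$ of $S_n(\cV)$, compatible in $n$, such that:
\begin{itemize}
\item[(i)] $\fF\tau_u\fF=m_u$ for all $R$ and $u$;
\item[(ii)] $\fF d\fF=\chi(d)d^\dagger$ for $d\in D^\times$, where $d^\dagger=d/\Nrd(d)\in D^\times$ and $\chi(d)$ is a scalar;
\item[(iii)] $\chi(z)=\varepsilon(z)^2$ for $z\in\Q_p^\times$.
\end{itemize}
\end{proposition}

\begin{proof}
Identify $\cV/p^mT$ with $\X$. Then $H_m:=p^{-m}T/p^mT$ becomes $\X[p^{2m}]$, on which $\langle\ ,\ \rangle$ is perfect. The module
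\[S^{(m)}:=[p^{2m}](x)^{-1}W(k)[\![x]\!]\big/W(k)[\![x]\!]\]
is free over $\cO(H_m)$ on one translation-invariant generator. Pullback by $[p]$ embeds $S^{(m)}$ in $S^{(m+1)}$, and the union $S^\natural$ satisfies $S^\natural/p^n=S_n(\cV)$.

Let $\vartheta$ be the invariant differential which equals $dx$ at the origin. For $f=h/[p^{2m}](x)\in S^{(m)}$ and $u\in H_m(\overline\Q_p)$ put
\[f^\sharp(u):=p^m\res_u(f\vartheta)=p^{-m}h(u).\]
Since $[p]^*\vartheta=p\vartheta$, the resulting function on $T(\overline\Q_p)[1/p]\cong\Q_p^2$ does not depend on $m$. This identifies $S^\natural\otimes\overline\Q_p$ with $C_c^\infty(\Q_p^2,\overline\Q_p)$. On the latter space we have the usual symplectic Fourier transform $\fF$, which is an involution. It sends $h$ to
\[w\longmapsto p^{-2m}\sum_{u\in H_m(\overline\Q_p)}h(u)\langle w,u\rangle.\]
The functional $h\mapsto p^{-2m}\sum_uh(u)$ is the sum of the residues of $h\vartheta/[p^{2m}](x)$. It is integral, as $[p^{2m}](x)$ is a unit times a monic polynomial. Hence $\fF$ preserves $S^{(m)}$. Identity (i) for the universal point of $H_m$ may be checked over $\overline\Q_p$, where it is clear.

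Next, an endomorphism of $S_n(\cV)$ commuting with all $\tau_u$ and $m_u$ is a scalar. Indeed, let $u$ run over the points of $p^mT$. A vector is fixed by the $\tau_u$ if and only if it descends to $\cV/p^mT$. It is fixed by the $m_u$ if and only if it is killed by the ideal of $p^{-m}T$. So the endomorphism preserves $S^{(m)}/p^n$. There it is $\cO(H_m)$-linear by Cartier duality, hence is multiplication by a translation-invariant function.

We have $d\tau_ud^{-1}=\tau_{du}$ and $dm_ud^{-1}=m_{d^\dagger u}$. Thus $\fF d\fF$ and $d^\dagger$ conjugate these operators in the same way, which gives (ii). Finally $(zf)^\sharp(u)=zf^\sharp(z^{-1}u)$, so $(\fF z\fF f)^\sharp(u)=z|z|^2f^\sharp(zu)$. As $z^\dagger=z^{-1}$, this is (iii).
\end{proof}

\subsection{The second action of $\SL_2(\Q_p)$}
Put $S=S(\cV^2)$ and $\Phi=1\otimes\fF$. We regard points of $\cV^2$ as row vectors, and let $G\times D^\times$ act on $S$ by
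\[(r(g,d)f)(v)=f(d^{-1}vg).\]
For $h\in G^1$ put $r_1(h)=r(h,1)$ and $r_2(h)=\Phi r_1(h)\Phi$. Let
\[\cG:=\{(g,h,d)\in G\times G\times D^\times:\ \det g=\det h\cdot\Nrd d\}.\]

\begin{theorem}\label{thm:weil}
There is a smooth action of $\cG$ on $S_n$ in which $(g,\diag(\nu,1),d)$ acts by $r(g,d)$, and $(1,h,1)$ acts by $r_2(h)$. The element $(1,\smatr1b01,1)$ acts as multiplication by $\langle bv_1,v_2\rangle$. For $z\in\Q_p^\times$, the element $(z,1,z)$ acts trivially and $(z,z,1)$ acts by $\varepsilon(z)^{-2}$.
\end{theorem}

\begin{proof}
The operator $r_1\smatr1b01$ is $\tau_{bv_1}$ in the second variable. The first factor $S_n(\cV)$ is a union of modules over the rings $R=\cO(p^{-m}T)/p^n$. Applying Proposition \ref{prop:fourier}(i) over these rings gives the formula for $r_2\smatr1b01$.

We check that $r_1$ and $r_2$ commute. Since $\delta$ is $G^1$-invariant, $r_2(U)$ commutes with $r_1(G^1)$. Conjugating by $\Phi$, we see that $r_1(U)$ commutes with $r_2(G^1)$. The group $G^1$ is generated by $U$ and $w=\smatr01{-1}0$. Let $\iota$ be the action of $-1$ on $S_n(\cV)$; it commutes with $\fF$. Then
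\[r_1(w)(f_1\otimes f_2)=f_2\otimes\iota f_1,\qquad r_2(w)(f_1\otimes f_2)=\fF f_2\otimes\fF\iota f_1.\]
Both products of these two operators equal $\fF\iota\otimes\fF\iota$.

Now $\cG=G^1\rtimes(G\times D^\times)$, where $(g,d)$ acts on $G^1$ as conjugation by $\diag(\det g/\Nrd d,1)$. We must show that $r(g,d)$ normalizes $r_2$ accordingly. We have just done this for $(g,1)$ with $g\in G^1$. For $g=\diag(a,1)$ it holds because $r(g,1)$ commutes with $\Phi$. For $(1,d)$ it holds because
\[\Phi\, r(1,d)\,\Phi=\chi(d)\,r(\diag(1,\Nrd d),d)\]
by Proposition \ref{prop:fourier}(ii). Finally, $(z,z,1)$ acts by $r_2(\diag(z^{-1},z))r(z,1)$. Writing scalars as elements of $D^\times$, this is $\chi(z)^{-1}(z\otimes z)(z^{-1}\otimes z^{-1})=\varepsilon(z)^{-2}$.
\end{proof}

In particular $\cG\cap(p^\Z)^3$ acts trivially. We let $(p^\Z)^3$ act trivially and define
\[\cW_n:=\Ind_{\cG\cdot(p^\Z)^3}^{G\times G\times D^\times}S_n.\]

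\section{Colmez's functor and the Lubin--Tate tower}\label{sec:LT}

\subsection{The theta lift}
We use the functors $f_!$ between classifying stacks from \cite{HeM}. For a closed normal subgroup $H$ of a $p$-adic Lie group $H'$, they give a functor $\RG_c(H,-)$ from complexes of smooth representations of $H'$ to those of $H'/H$. It commutes with colimits, is transitive in $H$, and satisfies the projection formula and Shapiro's lemma for compact induction from closed subgroups. For compact $H$ without $p$-torsion it is continuous cohomology. Using the tree, $\RG_c(G^1,X)$ is the cone of the corestriction from an Iwahori subgroup to the two maximal compact subgroups containing it. Poincar\'e duality for these three groups gives
\begin{equation}\label{eq:PD}
H^i_c(G^1,X)^\vee\cong\Ext^{3-i}_{G^1}(X,E/\cO).
\end{equation}

\begin{definition}\label{def:theta}
Let $\pi$ be a smooth representation of $G$, on which $\cG$ acts through its first projection. We put
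\[R\Theta(\pi):=\RG_c(G^1,S\otimes\pi),\qquad \Theta^i(\pi):=H^i(R\Theta(\pi)),\]
where $G^1$ is embedded in the first factor. The group $\cG/G^1=G\times D^\times$ acts on $\Theta^i(\pi)$. If $\pi=\Pi/\Pi^\circ$, we put $\Theta(\Pi):=\Hom(E/\cO,\Theta^0(\pi))[1/p]$.
\end{definition}

Twisting $\pi$ by $\eta\circ\det$ twists $\Theta^i(\pi)$ by $(\eta\circ\det)\boxtimes(\eta\circ\Nrd)$, and $\cS^i(\pi)$ by $\eta\boxtimes(\eta\circ\Nrd)$. So \emph{we assume from now on that $p\in Z$ acts trivially} on the representations to which these functors are applied.

\subsection{Colmez's functor}\label{sec:colmez}
Let $\varphi$ denote the $q$-power Frobenius. Let $L\supset k$ be a perfect field with a non-trivial absolute value, and put
\[\A_n(L):=W_n(L)/W_n(\fm_L).\]
The ideal $W_n(\fm_L)$ of $W_n(\cO_L)$ is flat and idempotent. Let $\cC_L$ be the abelian category of $p$-power torsion $W(\cO_L)$-modules $N$ with $W(\fm_L)\otimes N=N$, equipped with a semilinear bijection $\varphi$.

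\begin{lemma}\label{lem:ff}
Let $X$ be a torsion $W(k)$-module. Then $(X\otimes\A(L))^{\varphi=1}=X$, and a morphism $X\otimes\A(L)\to N$ in $\cC_L$ which vanishes on $X$ is zero. In particular $X\mapsto X\otimes\A(L)$ is fully faithful.
\end{lemma}

\begin{proof}
The first claim reduces to $(L/\fm_L)^{\varphi=1}=k$. A non-zero subobject of $L/\fm_L$ contains an element of absolute value $>1$, and its images under the powers of $\varphi$. Hence $L/\fm_L$ is simple in $\cC_L$. Given a non-zero morphism, choose a minimal finite $X_1\subset X$ such that it is non-zero on $X_1\otimes\A(L)$. It then factors there through an injection $L/\fm_L\to N$, so it does not vanish on $X_1$.
\end{proof}

Let $C=\mathbb C_p^\flat$, let $1+t\in C$ be a compatible system of primitive $p$-power roots of unity, and put $K=k(\!(t^{1/p^\infty})\!)$. We let $w\in\WQ$ act on $C$ by the Galois action composed with the power of the absolute Frobenius which makes it $\overline\F_p$-linear. Then $w(1+t)=(1+t)^{\mathrm{rec}(w)}$.

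A smooth representation $X$ of $U$ is a $W(\cO_K)$-module, with $\smatr1b01$ acting as $[1+t]^b$. Passing to the limit along corestrictions for the subgroups $p^{-m}\Z_p$ gives
\begin{equation}\label{eq:U}
\RG_c(U,X)=[\,W(\fm_K)\otimes_{W(\cO_K)}X\to X\,]\quad\text{in degrees }0,1.
\end{equation}
If $X$ is a smooth representation of $P$, put
\[N(X):=X\otimes_{W(\cO_K)}W(\fm_C),\qquad \V(X):=N(X)^{\varphi=1}.\]
Here $\varphi$ acts by $\diag(q,1)\otimes\varphi$, and $w\in\WQ$ acts by $\diag(\mathrm{rec}(w),1)\otimes w$. The functor $N$ is exact. We call $X$ \emph{\'etale} if $N(X)\cong\V(X)\otimes\A(C)$ in $\cC_C$. By Lemma \ref{lem:ff} there is then a unique such isomorphism which is the identity on $\V(X)$, and it is $\WQ$-equivariant. Almost \'etale descent gives $N(X)^{G_K}=W(\fm_K)\otimes X$. So for \'etale $X$, the $P$-representation $W(\fm_K)\otimes X$ is functorially determined by $\V(X)$.

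We recall why $\V$ extends Colmez's functor. Let $\Delta$ be the $(\varphi,\Gamma)$-module of a Galois module $V$, and let $\widetilde\Delta\supset\widetilde\Delta^+$ be the $G_K$-invariants in $V\otimes W(C)\supset V\otimes W(\cO_C)$. When Colmez's representation $\Pi(\Delta)$ of $G$ is defined, there is an exact sequence of $B$-modules
\[0\to\widetilde\Delta/\widetilde\Delta^+\to\Pi(\Delta)\to\Delta^\sharp/\Delta^\natural\to0;\]
see \cite{Co} and \cite[Cor.~III.26]{CD}. The last term is finite if $V$ is finite. Every smooth representation of finite length with a central character is some $\Pi(\Delta)$, up to finite modules \cite[\S III]{CD}. If $V=\rho$ is absolutely irreducible of dimension two, the last term is zero and $\widetilde\Delta^+=(\rho\otimes W(\fm_C))^{G_K}$. Also, admissible representations with a central character are locally of finite length \cite[Thm.~2.3.8]{Em}. Since $N$ kills finite modules, we obtain:

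\begin{theorem}[Colmez]\label{thm:colmez}
An admissible smooth representation of $G$ with a central character is \'etale, and $\V$ agrees on it with Colmez's functor. If $\Pi=\Pi(\rho)$, then $\V(\pi)\approx\rho/\rho^\circ$ for a lattice $\rho^\circ$, and $W(\fm_K)\otimes\pi\to\pi$ is an isogeny.
\end{theorem}

\subsection{Compact supports and local cohomology}
On a perfectoid space of characteristic $p$, consider the \'etale sheaf $\A_n=W_n(\mathcal O)/W_n(\mathcal O^{\circ\circ})$, where $\mathcal O^{\circ\circ}$ is the sheaf of topologically nilpotent functions. It is acyclic on affinoids and compatible with quasi-pro-\'etale pullback, so it is defined on locally spatial diamonds. There is an exact sequence
\begin{equation}\label{eq:AS}
0\to W_n(k)\to\A_n\xrightarrow{\varphi-1}\A_n\to0.
\end{equation}

For the spaces below, $\RG_c$ is the derived functor of sections with quasi-compact support. If a $p$-adic Lie group acts, we derive it on equivariant sheaves in the sense of \cite[\S2]{Sc}, and get a complex of smooth representations. We use the following formal properties, which hold for $p$-torsion coefficients: compatibility with colimits and with compact induction, excision for closed subsets stable under generalization, and the Hochschild--Serre isomorphism for torsors under compact groups.

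\begin{lemma}\label{lem:loccoh}
Let $A$ be a perfect $k$-algebra, and let $I=(x_1,\dots,x_r)$ and $J\subset\sqrt I$ be finitely generated ideals. Let $\hat A$ be the $I$-adic completion, and let $Y$ be the complement of $V(J)$ in $\Spa(\hat A,\hat A)$. Then, functorially,
\[\RG_c(Y,\A_n)\cong\RG_I\big(W_n(\sqrt J)\big)[1].\]
\end{lemma}

\begin{proof}
By excision, the general case follows from the case $J=I$ for $A$ and for $A/\sqrt J$. So let $J=I$; then $Y$ is quasi-compact. The functor $\RG_I$ kills $\RG(Y,W_n(\mathcal O))$ and does not change $\RG(Y,\A_n)$. This gives a natural map
\[\RG_I(W_n(\sqrt I))[1]\to\RG_I\RG(Y,W_n(\mathcal O^{\circ\circ}))[1]\cong\RG(Y,\A_n).\]
To see that it is an isomorphism we may take $n=1$.

Cover $Y$ by the affinoid perfectoid spaces $Y_i=\{|x_j|\leq|x_i|\neq0\text{ for all }j\}$. Let $A_0=k[x_1^{1/p^\infty},\dots,x_r^{1/p^\infty}]$ be the perfect polynomial ring. For $\emptyset\neq\Sigma\subset\{1,\dots,r\}$, let $\mathfrak a_\Sigma$ be the span of the Laurent monomials of positive total degree whose exponents outside $\Sigma$ are $\geq0$. Then
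\[\A_1\Big(\bigcap_{i\in\Sigma}Y_i\Big)=A[x_i^{-1}:i\in\Sigma]\big/(A\otimes_{A_0}\mathfrak a_\Sigma).\]
The \v Cech complex of the $\mathfrak a_\Sigma$ is graded by monomials. A monomial of positive degree cannot have all its exponents negative, so its graded piece is acyclic unless all exponents are $\geq0$. Hence this complex resolves the augmentation ideal of $A_0$. Each $\mathfrak a_\Sigma$ is the kernel of a surjection of perfect $A_0$-algebras, and perfect algebras are Tor-independent \cite[Lem.~3.16]{BS}. So after tensoring with $A$ the complex resolves $\sqrt I$. Therefore $\RG(Y,\A_1)$ is the cone of the map from $\sqrt I$ to the \v Cech complex of the localizations of $A$, which is $\RG_I(\sqrt I)[1]$.
\end{proof}

\begin{lemma}\label{lem:torsor}
Let $H$ be $G^1$ or $U$, and let $Y\to Y'$ be an $H$-torsor of partially proper diamonds over $C$. Assume that $\RG_c(Y,\A_n)$ is concentrated in degree $1$ for all $n$. If $\cF_\pi$ is the sheaf on $Y'$ attached to a smooth representation $\pi$ of $H$, then
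\[H^{i+1}_c(Y',\cF_\pi\otimes\A)\cong H^i_c\big(H,H^1_c(Y,\A)\otimes\pi\big).\]
\end{lemma}

\begin{proof}
Tensor an injective resolution $\pi^\bullet$ of $\pi$ with the chain complex of the tree of $G^1$. The terms are sums of representations $\cInd_{H_0}^H\pi^j$ with $H_0$ compact open. The corresponding sheaf is the extension by zero along the \'etale map $Y/H_0\to Y'$. By Hochschild--Serre, its tensor product with $\A$ has compactly supported cohomology $(H^1_c(Y,\A)\otimes\pi^j)^{H_0}$, in degree $1$ only. The total complex of these groups computes both sides.
\end{proof}

\subsection{Proof of Theorem \ref{thm:intro-LT}}
By \cite[Thm.~6.4.1]{SW}, the tilt of $M_\infty$ is the locus in $\cV^2_C$ where $\delta(v_1,v_2)$ is a $\Q_p^\times$-multiple of the point $1+t\in\tmu(\cO_C)$. The groups $G$ and $D^\times$ act on $\cV^2$, and the Weil descent datum is given by the above action of $\WQ$ on $C$. Let $M^1$ be the fibre over $1+t$. Then $M_\infty=M^1\times^{G^1}G$. The period maps make $M^1$ a $G^1$-torsor over $\bP^1$, and a $D^1$-torsor over $\Omega=\bP^1\setminus\bP^1(\Q_p)$.

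Write $\Spf A$ for the special fibre of $\cV^2$. It is an $\cO_K$-algebra via $\delta$. By Theorem \ref{thm:weil}, the resulting $W(\cO_K)$-module structure on $S_n$ is the one given by $r_2(U)$. Apply Lemma \ref{lem:loccoh} to $A\otimes_{\cO_K}\cO_C$, with $I=(x_1,x_2)$ and $J=(t)$. As $W_n(\fm_C)$ is flat over $W_n(\cO_K)$, we get
\begin{equation}\label{eq:M1}
\RG_c(M^1,\A_n)\cong S_n\otimes_{W(\cO_K)}W(\fm_C)[-1].
\end{equation}
A triple $(g,d,w)$ preserves $M^1$ when $\det g=\mathrm{rec}(w)\Nrd d$. By functoriality it then acts on the right-hand side by $(g,\diag(\mathrm{rec}(w),1),d)\otimes w$. The Frobenius $\varphi$ of $A$ is pullback by $p$. So the Frobenius of $\A_n$ acts by $(p,\diag(q,1),1)\otimes\varphi$.

\begin{theorem}\label{thm:LT}
\emph{(i)} There is a $G\times D^\times\times\WQ$-equivariant exact sequence
\[0\to H^1_c(M_\infty/p^\Z,W_n(k))\to N(\cW_n)\xrightarrow{\varphi-1}N(\cW_n)\to H^2_c(M_\infty/p^\Z,W_n(k))\to0.\]

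\emph{(ii)} For admissible $\pi$, the representation $\Theta^i(\pi)$ is \'etale, and $\V(\Theta^i(\pi))\cong\cS^{i+1}(\pi)$ as representations of $\WQ\times D^\times$.
\end{theorem}

\begin{proof}
(i) Restriction to the first factor identifies $\cW_n$ with $\Ind_{G^1p^\Z}^GS_n$. Inducing \eqref{eq:M1}, we get $\RG_c(M_\infty/p^\Z,\A_n)\cong N(\cW_n)[-1]$. The formulas above show that this respects the group actions and $\varphi$. Now use \eqref{eq:AS}.

(ii) By \cite[Thm.~3.2]{Sc}, the map $\cS^i(\pi)\otimes\cO_{\mathbb C_p}/p\to H^i(\bP^1,\cF_\pi\otimes\mathcal O^+/p)$ is an almost isomorphism when $p\pi=0$. By d\'evissage and passage to the limit, $\cS^i(\pi)\otimes\A(C)\cong H^i(\bP^1,\cF_\pi\otimes\A)$ in general. Lemma \ref{lem:torsor} and \eqref{eq:M1} identify the right-hand side with $N(\Theta^{i-1}(\pi))$. This respects $\varphi$, because $p$ acts trivially on $\pi$.
\end{proof}

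\subsection{Two computations}
The first is modelled on Kudla's computation of the Jacquet modules of the classical Weil representation \cite{Ku}.

\begin{lemma}\label{lem:vanish}
Let $\Pi=\Pi(\rho)$ with $\rho$ absolutely irreducible.
\begin{itemize}
\item[(i)] $\RG_c(U,\pi)\approx0$.
\item[(ii)] $\RG_c(G^1,X\odot\pi)\approx0$ if $G^1$ acts trivially on $X$, or if $X$ is induced from a representation of $B^1/U$.
\item[(iii)] The maps $W(\fm_K)\otimes\Theta^i(\pi)\to\Theta^i(\pi)$ are isogenies.
\item[(iv)] There is a spectral sequence with $E_2^{a,b}=H^a(D^1,\cS^b(\pi))$ and abutment $\approx0$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) follows from \eqref{eq:U} and Theorem \ref{thm:colmez}. By Shapiro's lemma it implies the induced case of (ii). For the other case it suffices, by \eqref{eq:PD}, to treat $\Ext^i_{G^1}(\pi,E/\cO)$. Let $\zeta$ be the central character of $\pi$. This group is the sum, over the square roots $\eta$ of $\zeta$, of the groups $\Ext^i_{G,\zeta}(\pi,(\eta\circ\det)\otimes E/\cO)$. These may be computed in the locally admissible category \cite[\S5.4]{Pa13}. The centre of that category is a product of pseudo-deformation rings \cite{Pa13}. It acts on the two arguments through different $\cO$-valued points, since $\rho$ is irreducible. So these groups are $\approx0$.

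(iii) By \eqref{eq:U} we must show that $\RG_c(U,R\Theta(\pi))\approx0$. Let $A'=A/(t^{1/p^\infty})$. For the action $r_2$, \eqref{eq:U} gives $\RG_c(U,S_n)=\RG_{\fm_A}(W_n(A'))[1]$. If $v_2\neq0$, then $\delta(v_1,v_2)=0$ if and only if $v_1\in\Q_pv_2$ (see \eqref{eq:line} below). So the analytic locus of $\Spa A'$ is induced from the $B^1$-space $\{0\}\times(\cV\setminus0)$. By Lemma \ref{lem:loccoh}, $\RG_c(U,S_n)$ is therefore the quotient of $\Ind_{B^1}^{G^1}\A_n(k(\!(x^{1/p^\infty})\!))$ by the constants $W_n(k)$. We conclude by (ii).

(iv) By \eqref{eq:M1} and Hochschild--Serre, $H^i(D^1,S_n)\otimes W(\fm_C)=H^{i+1}_c(\Omega,\A_n)$. By excision this is $\mathrm{St}\otimes\A_n(C)$ for $i=0$, where $\mathrm{St}$ is the Steinberg representation. It has trivial $G^1$-action for $i=1$, and vanishes otherwise. Hence $N(\RG(D^1,R\Theta(\pi)))\approx0$ by (ii). Apply Theorem \ref{thm:LT}(ii) and Lemma \ref{lem:ff} to the hypercohomology spectral sequence.
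\end{proof}

Here and below we use the following facts on the Fargues--Fontaine curve \cite[Ch.~II]{FS}. We have $\cV=H^0(\mathcal O(1/2))$ and $\tmu=H^0(\mathcal O(1))$, and $\delta$ is the exterior product. A non-zero section $v$ of $\mathcal O(1/2)$ vanishes nowhere, so it gives an exact sequence
\begin{equation}\label{eq:line}
0\to\Q_p\xrightarrow{\ v\ }\cV\xrightarrow{\delta(v,\cdot)}\tmu\to0.
\end{equation}

The second computation uses the quotient of $M_\infty$ by $B$ studied in \cite{Lu}. Let $\xi:\cO_D^\times\to k^\times$ be the action on the tangent space of $\X_k$.

\begin{lemma}\label{lem:PS}
Let $\sigma=\Ind_B^G\chi_1\otimes\chi_2$, with $\chi_1,\chi_2$ valued in $\F^\times$. Then $\WQ$ acts on $\cS^1(\sigma)$ by $\chi_2$. If $\chi_1/\chi_2=\varepsilon^j$ on $\Z_p^\times$ with $1\leq j\leq p-2$, then $\cS^1(\sigma)$ contains the character $\xi^j\cdot(\chi_2\circ\Nrd)$ of $\cO_D^\times$.
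\end{lemma}

\begin{proof}
By \eqref{eq:line}, the map $v\mapsto v_1$ makes $M^1$ a $U$-torsor over $(\cV\setminus0)_C$. By Lemma \ref{lem:loccoh}, the compactly supported $\A_1$-cohomology of the base is $Q\otimes\A_1(C)[-1]$, where $Q=\A_1(k(\!(x^{1/p^\infty})\!))$. Lemma \ref{lem:torsor} and Shapiro's lemma give
\[\cS^1(\sigma)\otimes\A_1(C)\cong H^0_c(\Q_p^\times,Q\otimes\chi_1\chi_2^{-1})\otimes\A_1(C).\]
We may compute the action of $(d,w)$ using $g=\diag(1,\mathrm{rec}(w)\Nrd d)$, which fixes $v_1$. So it is the natural action on $Q\otimes\A_1(C)$ multiplied by $\chi_2(\mathrm{rec}(w)\Nrd d)$. Passing to $\fm_C$-torsion replaces $\A_1(C)$ by $\overline\F_p$, on which $\WQ$ acts trivially. This proves the first claim.

The group $H^0_c$ contains the $p^\Z$-coinvariants of the $\Z_p^\times$-invariants. An element $d\in\cO_D^\times$ sends $x$ to $\xi(d)^{-1}x$ modulo $x^p$. Since $j<p-1$, it multiplies $x^{-j}\in Q$ by $\xi(d)^j$. So $x^{-j}$ gives a $\Z_p^\times$-invariant vector. It is non-zero in the coinvariants, because $p^\Z$ permutes the monomials of negative degree freely.
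\end{proof}

\section{A doubling argument}\label{sec:doubling}

For an admissible representation $\pi$ with a central character, consider the $\WQ$-module
\[\cE(\pi):=\V(\pi)(-1)\oplus\bigoplus_i\cS^i(\pi).\]
A $\WQ$-module is \emph{of type} $X$ if it is a subquotient of a direct sum of copies of $X$. We call $X$ and $X'$ \emph{disjoint} if one power of $p$ kills all modules which are of both types. This section proves the following result.

\begin{theorem}\label{thm:doubling}
Let $\Pi=\Pi(\rho)$ with $\rho$ absolutely irreducible, and let $\zeta$ be its central character. Let $\pi'$ be admissible and divisible with central character $\zeta^{-1}$. Assume that $\cS^i(\pi')\approx0$ for $i\neq1$, and that $\cE(\pi)$ and $\cE(\pi')\otimes\zeta$ are disjoint. Then there is a spectral sequence of $\WQ\times\WQ$-modules up to isogeny with
\[E_2^{a,b}=H^a\big(D^\times/Z,\ \cS^{b+1}(\pi)\odot\cS^1(\pi')\big),\]
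whose abutment is $\V(\pi)(-1)\odot\V(\pi')(-1)$, placed in degree $0$.
\end{theorem}

\subsection{Two Galois actions}\label{sec:F}
We need a two-variable form of $N$ which remembers both Frobenius elements and ignores the diagonal.

For $r>0$, let $|\cdot|_r$ be the tensor product of the norms $|\cdot|$ and $|\cdot|^r$ on $C\otimes_{\overline\F_p}C$. A finite-dimensional $\overline\F_p$-subspace of $C$ has a basis with distinct absolute values. In such bases, $|\sum c_{ij}a_i\otimes b_j|_r$ is the maximum of $|a_i||b_j|^r$ over $c_{ij}\neq0$. So $|f|_r$ is continuous in $r$. The norm is multiplicative, as the associated graded ring is the domain $\overline\F_p[\Q^2]$. Let $L$ be the fraction field, and $L_r=(L,|\cdot|_r)$.

The ideals $\fm_{L_r}$ are the stalks of a subsheaf $\fm$ of the constant sheaf $L$ on $\R_{>0}$. The group $\WQ^2$ acts on $L$ and permutes the norms up to powers, so $\fm$ is an equivariant sheaf. Put $\A_{\R}=W(L)/W(\fm)$. Let $\cC$ be the abelian category of $\WQ^2$-equivariant sheaves on $\R_{>0}$ with an automorphism $\varphi$, whose stalks are given compatible structures of objects of $\cC_{L_r}$. By Lemma \ref{lem:ff}, and because $\R_{>0}$ is connected,
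\begin{equation}\label{eq:ff}
X\longmapsto X\otimes\A_\R\ \text{ is exact and fully faithful on torsion $\WQ^2$-modules.}
\end{equation}

Let $\Lambda=W(\cO_K\otimes_k\cO_K)$, and write $t,t'$ for the two variables. For a complex $X$ of smooth representations of $P\times P$, put
\[F(X):=X\otimes^L_\Lambda W(\fm)[-1].\]
Its cohomology sheaves are objects of $\cC$, with $\WQ^2$ and $\varphi$ acting as in \S\ref{sec:colmez}.

\begin{lemma}\label{lem:F}
\begin{itemize}
\item[(i)] Tensoring $X$ with $W(\fm_K)$ in either variable does not change $F(X)$.
\item[(ii)] If $\sigma,\sigma'$ are \'etale, then $H^iF(\sigma\odot\sigma')\cong H^i(\V(\sigma)\odot\V(\sigma'))\otimes\A_\R$, where $\odot$ is taken in the derived sense.
\item[(iii)] Let $0\neq f\in\cO_K\otimes_k\cO_K$. If a $p$-power torsion $\Lambda$-module $X$ is killed by $[f^{1/p^m}]$ for all $m$, then $X\otimes^L_\Lambda W(\fm_{L_r})=0$.
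\end{itemize}
\end{lemma}

\begin{proof}
In either variable, $\fm_K\otimes\fm=\fm_C\otimes\fm=\fm$ and $C\otimes\fm=L$. This gives (i). For (ii), resolve $\A(C)$ by $W(\fm_C)\to W(C)$. Tensoring $W(\fm)$ with it in the first variable gives $\A_\R$. Tensoring again in the second variable gives $\A_\R[1]$. In (iii), the Tor groups are unchanged by $W(\fm_{L_r})\otimes-$ and are killed by $W(\fm_{L_r})$.
\end{proof}

\subsection{The Pl\"ucker quadric}
We now work over $k$, without the base field $C$. For $v\in\cV^4$ put $\omega_{ij}=\delta(v_i,v_j)$. Consider the spaces
\begin{align*}
Y&=\{v\in\cV^4:\ \omega_{12}\neq0,\ \omega_{34}\neq0\},\\
\mathcal Q&=\{\omega\in\textstyle\bigwedge^2\Q_p^4\otimes\tmu:\ \omega_{12}\omega_{34}-\omega_{13}\omega_{24}+\omega_{14}\omega_{23}=0,\ \omega_{12}\neq0,\ \omega_{34}\neq0\},\\
\partial&=\{([a],\omega)\in\bP^3(\Q_p)\times\mathcal Q:\ \omega\in a\wedge\tmu^4\}.
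\end{align*}
The equation is taken in $H^0(\mathcal O(2))$. Thus $\mathcal Q$ is a closed subset, stable under generalization, of a perfectoid space. We let $t,t'$ be the coordinates of $\omega_{12},\omega_{34}$. A superscript $\circ$ means that we remove the closed locus where $\omega_{34}\in\Q_p^\times\omega_{12}$.

\begin{lemma}\label{lem:quadric}
The map $Y^\circ\to\mathcal Q^\circ$ is a $D^1$-torsor over an open subspace, and $\partial^\circ$ maps isomorphically onto the closed complement.
\end{lemma}

\begin{proof}
A non-zero section of $\mathcal O(1)$ has a single zero, which determines it up to $\Q_p^\times$. So on $\mathcal Q^\circ$ the section $\omega$ vanishes nowhere on the curve. By the Pl\"ucker embedding, $\mathcal Q^\circ$ parametrizes rank two quotient bundles $\mathcal O^4\to\mathcal N$ with an isomorphism $\det\mathcal N\cong\mathcal O(1)$, subject to the conditions on $\omega_{12},\omega_{34}$. At a geometric point, $\mathcal N$ has degree $1$ and slopes $\geq0$. Hence it is $\mathcal O(1/2)$ or $\mathcal O\oplus\mathcal O(1)$.

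The first case defines an open subspace. Over it, the isomorphisms $\mathcal N\cong\mathcal O(1/2)$ which respect determinants form a $D^1$-torsor \cite[Ch.~II]{FS}, and this torsor is $Y^\circ$. In the second case the quotient map is a pair $(a,s)\in\Q_p^4\times\tmu^4$, and $\omega=a\wedge s$. Conversely, such an expression for $\omega$ gives $\mathcal N\cong\mathcal O\oplus\mathcal O(1)$, and $[a]$ is determined by $\mathcal N$. So $\partial^\circ$ maps to the complement by a quasi-compact separated map which is bijective on geometric points, hence is an isomorphism.
\end{proof}

Define the group
\[\cJ=\frac{\{(g,h,g',h',c)\in G\times P\times G\times P\times\Q_p^\times:\ \det g=c\det h,\ \det g'=c\det h'\}}{\{(z,1,z,1,z^2):z\in\Q_p^\times\}}.\]
It acts on $\mathcal Q$ and $\partial$ by $\omega\mapsto c^{-1}\gamma^{\rm t}\omega\gamma$ and $a\mapsto a\gamma$, where $\gamma=\diag(g,g')$. It acts on the sheaf $\A$ by pullback followed by multiplication by $[1+t]^b[1+t']^{b'}$, where $b,b'$ are the upper right entries of $h,h'$. Replacing $c$ by $d\in D^\times$, with $c=\Nrd d$, gives an extension of $\cJ$ by $D^1$ which acts on $Y$.

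Let $\cK$ be the kernel of $\cJ\to P\times P$. For a space $Y'$ with an action of $\cJ$, put
\[T(Y'):=\RG_c\big(\cK,\RG_c(Y',\A\otimes(\pi\odot\pi'))\big).\]
This is a complex of representations of $P\times P$. We define $T(Y/D^1)$ in the same way, inserting $\RG(D^1,-)$.

At a point where $\omega_{34}=a\omega_{12}$, the stalk of $\A$ is killed by the $[f^{1/p^m}]$ for $f=(1+t)^a-(1+t')$. By Lemma \ref{lem:F}(iii) and the projection formula, passing from $Y$ or $\partial$ to $Y^\circ$ or $\partial^\circ$ does not change $FT$. So Lemma \ref{lem:quadric} gives an exact triangle
\begin{equation}\label{eq:triangle}
FT(\partial)[2]\to FT(Y/D^1)[3]\to FT(\mathcal Q^\circ)[3].
\end{equation}

\subsection{Proof of Theorem \ref{thm:doubling}}
We compute the three terms of \eqref{eq:triangle}.

\subsubsection{The middle term}
By Lemma \ref{lem:loccoh}, $\RG_c(Y,\A)[3]$ is $S\otimes S$ tensored with $W(\fm_K)$ in both variables. The preimage of $\cK$ in the group acting on $Y$ contains $(G^1\times G^1\times D^1)/\{\pm1\}$ with quotient $D^\times/ZD^1$, which has order $4$. Hence
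\[H^i\big(FT(Y/D^1)[3]\big)=H^i\big(D^1,F(R\Theta(\pi)\odot R\Theta(\pi'))\big)^{D^\times}.\]
By Theorem \ref{thm:LT}(ii) and Lemma \ref{lem:F}(ii), this is, up to isogeny, the abutment of a spectral sequence with terms $E_2^{a,b}\otimes\A_\R$. By \eqref{eq:ff}, the differentials come from maps of $\WQ^2$-modules.

\subsubsection{The boundary term}
A point of $\partial$ has $(a_1,a_2)\neq0$ and $(a_3,a_4)\neq0$, and $\cJ$ is transitive on such $[a]$. The stabilizer $\cJ_0$ of $[0:1:0:1]$ consists of the tuples with $g,g'\in P$. The fibre is the locus $tt'\neq0$ in $\tmu^3$, with coordinates $(\omega_{12},\omega_{34},\omega_{24})$. If $\beta,\beta'$ are the upper right entries of $g,g'$, the action on the fibre is
\[(\omega_{12},\omega_{34},\omega_{24})\longmapsto\big(\det(h)\omega_{12},\ \det(h')\omega_{34},\ c^{-1}(\omega_{24}+\beta\omega_{12}-\beta'\omega_{34})\big).\]
By Lemmas \ref{lem:loccoh} and \ref{lem:F}(i), we may replace $\RG_c(\partial,\A)[2]$ by $\cInd_{\cJ_0}^{\cJ}S(\tmu^3)$. By \eqref{eq:mahler} and \eqref{eq:mahler2}, $S(\tmu^3)$ is $C_c^\infty(\Q_p^3)$, on which $\cJ_0$ acts by affine maps twisted by $\varepsilon(c/\det hh')$. We filter it using the open set $\xi_3\neq0$.

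On functions on $\{\xi_3=0\}$, the subgroup $\{(g,1,g',1,1):g,g'\in U\}$ acts trivially. It is normal in $\cJ_0\cap\cK$. So this piece contributes $\approx0$, by Shapiro's lemma and Lemma \ref{lem:vanish}(i).

The set $\{\xi_3\neq0\}$ is the orbit of $(0,0,1)$. The stabilizer of this point is given by $c=1$, $\beta=b$, $\beta'=-b'$. It maps isomorphically to $P\times P$; on it $g=h$, and $g'$ is the conjugate of $h'$ by $\diag(-1,1)\in P$. By Shapiro's lemma this piece contributes $\pi(-1)\odot\pi'(-1)$. Theorem \ref{thm:colmez} and Lemma \ref{lem:F}(ii) now give
\[FT(\partial)[2]\approx\big(\V(\pi)(-1)\odot\V(\pi')(-1)\big)\otimes\A_\R.\]

\subsubsection{The quadric}
It remains to prove that each cohomology sheaf $\cM$ of $FT(\mathcal Q^\circ)$ is $\approx0$. We work in $\cC$ up to isogeny. By the two previous steps and \eqref{eq:ff}, $\cM$ has a finite filtration with graded pieces $X\otimes\A_\R$, where $X$ is a subquotient of some $E_2^{a,b}$ or of $\V(\pi)(-1)\odot\V(\pi')(-1)$. Computing $E_2^{a,b}$ with locally constant cochains, we may take $X$ of type $\cE(\pi)$ for the first copy of $\WQ$, and of type $\cE(\pi')$ for the second.

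The involution which exchanges $\omega_{12}$ and $\omega_{34}$ and fixes the other coordinates preserves $\mathcal Q^\circ$. It intertwines the action of $\cJ$ on $(\mathcal Q^\circ,\A)$ with its twist by the automorphism
\[(g,h,g',h',c)\longmapsto(\lambda g,h',g',h,\lambda c),\qquad \lambda=\det h'/\det h.\]
Indeed, the first tuple scales $\omega_{12},\omega_{34}$ by $\det h,\det h'$, the second scales them by $\det h',\det h$, and the two act alike on the other coordinates. This automorphism preserves $\cK$ and twists $\pi\odot\pi'$ by $\zeta(\lambda)$. Therefore $\cM$ is isomorphic to the object obtained from it by exchanging the two variables and twisting by $\zeta\boxtimes\zeta^{-1}$.

So $\cM$ has a second finite filtration, with pieces $X'\otimes\A_\R$ where $X'$ is of type $\cE(\pi')\otimes\zeta$ for the first copy of $\WQ$. By \eqref{eq:ff} and disjointness, every map from a piece of the first filtration to a piece of the second is zero up to isogeny. Hence so is the identity of $\cM$. This proves Theorem \ref{thm:doubling}.\qed

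\section{The main result}\label{sec:main}

Let $\Pi=\Pi(\rho)$ with $\rho$ absolutely irreducible, and let $\zeta$ be its central character. Note that $\pi^U=\pi^{G^1}$ is finite, because $\pi$ is admissible and $\Pi^{G^1}=0$.

\subsection{The Galois action}

\begin{theorem}\label{thm:typic}
We have $\cS^i(\pi)\approx0$ for $i\neq1$, and $\cS^1(\Pi)\cong\rho(-1)\otimes\JL(\rho)$ with $\JL(\rho)\neq0$.
\end{theorem}

\begin{proof}
We first construct a representation $\pi'$ to test against. Let $\theta$ be a character of $\cO_D^\times$ over $\F$ which does not factor through $\Nrd$ and equals $\zeta^{-1}$ on $\Z_p^\times$. Up to conjugation by $D^\times$, we have $\theta=\xi^j\cdot(\mu\circ\Nrd)$ with $1\leq j\leq(p+1)/2\leq p-2$. Extend $\mu$ to a character $\chi_2$ of $\Q_p^\times$. Put $\chi_1=\zeta^{-1}\chi_2^{-1}$ and $\sigma_\theta=\Ind_B^G\chi_1\otimes\chi_2$.

If $\chi_2(p)^2\neq1$, the block of $\sigma_\theta$ consists of $\sigma_\theta$ and $\Ind_B^G\chi_2\varepsilon\otimes\chi_1\varepsilon^{-1}$. We use three known facts about such a block.
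\begin{itemize}
\item The functors $\cS^0$ and $\cS^2$ vanish on it (\cite[Prop.~4.7]{Sc}, \cite[Thm.~4.6]{Lu}).
\item It contains a divisible admissible representation $\pi_\theta\supset\sigma_\theta$, with central character $\zeta^{-1}$, which is injective among representations of $\GL_2(\Z_p)$ with this central character (\cite[Thm.~5.2]{Pa15}; see \cite[Prop.~4.3]{HW}).
\item For such $\pi_\theta$, the representation $\cS^1(\pi_\theta[\varpi])$ of $\cO_D^\times/(1+p\Z_p)$ is injective over $\F$ \cite[Prop.~4.12]{HW}.
\end{itemize}
By Lemma \ref{lem:PS} and the formula $\V(\sigma_\theta)=\chi_2\varepsilon$, the irreducible subquotients of $\cE(\pi_\theta)$ are among $\chi_2$ and $\chi_1\varepsilon^{-1}$. The module $\cE(\pi)$ is locally finite and has finitely many irreducible subquotients up to isomorphism: those of $\cS^i(\pi)$ already occur in its $\cO_D^\times$-socle, which is finite. After enlarging $\F$, we can thus choose $\chi_2(p)$ so that $\cE(\pi)$ and $\cE(\pi_\theta)\otimes\zeta$ are disjoint. Let $\pi'=\bigoplus_\theta\pi_\theta$ and $I=\cS^1(\pi')$.

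The module $I$ is divisible and $I[\varpi]$ is injective for $D^1$. So for every smooth representation $X$ of $D^\times$ with central character $\zeta$, the module $X\odot I$ is acyclic for $D^\times/Z$. In particular
\[\Psi(X):=(X\odot I)^{D^\times}\]
is exact in $X$. An irreducible $X$ on which $D^1$ acts non-trivially is dual to the induction of some $\theta$, and then $\Psi(X)\neq0$ by Lemma \ref{lem:PS}. So if $\Psi(X)=0$, then $D^1$ acts trivially on all irreducible subquotients of $X$. As $D^1$ has no non-trivial finite quotient of $p$-power order, it then acts trivially on $X$.

Theorem \ref{thm:doubling} now gives
\[\Psi(\cS^2(\pi))\approx0,\qquad \Psi(\cS^1(\pi))\approx\V(\pi)(-1)\odot\V(\pi')(-1).\]
In particular $\cS^1(\Pi)\neq0$. Let $a\in\cO[\WQ]$ annihilate $\rho(-1)$. By exactness, $\Psi$ kills $p^m\cS^2(\pi)$ and $p^ma\,\cS^1(\pi)$ for large $m$. So $D^1$ acts trivially on both.

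We have $\cS^0(\pi)=\cS^0(\pi^{G^1})\approx0$ by \cite[Prop.~4.7]{Sc}. Hence Lemma \ref{lem:vanish}(iv) gives $H^0(D^1,\cS^1(\pi))\approx0$ and $H^3(D^1,\cS^2(\pi))\approx0$. By Poincar\'e duality, $H^3(D^1,-)$ is the functor of coinvariants. It follows that $\cS^2(\pi)\approx0$, and that $a$ kills $\cS^1(\Pi)$. Thus $E[\WQ]$ acts on $\cS^1(\Pi)$ through the matrix algebra $\mathrm{End}_E(\rho(-1))$, which gives the factorization.
\end{proof}

\subsection{The theta lift of $\Pi(\rho)$}
The next lemma is a variant of results of Pa\v sk\=unas \cite{Pa07} on restriction to $B$.

\begin{lemma}\label{lem:borel}
Let $X,X'$ be smooth representations of $G$, with $X$ \'etale. Every $B$-equivariant map $f:X\to X'$ is $G$-equivariant modulo $X'^{G^1}$.
\end{lemma}

\begin{proof}
As $G^1$ is perfect, we may assume $X'^{G^1}=0$. The map $x\mapsto(g\mapsto g^{-1}f(gx))$ from $X$ to $X'\otimes C^\infty(B\backslash G)$ is $G$-equivariant. We must show that its composite $f'$ with the projection to $X'\otimes\mathrm{St}$ is zero.

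As a representation of $P$, this last module is $X'\otimes C_c^\infty(U)$, and after untwisting $U$ acts on the second factor only. By \eqref{eq:mahler}, its image under $N$ is $X'\otimes\A(C)$, with $\varphi$ acting by $\diag(q,1)\otimes\varphi$. A non-zero $\varphi$-invariant tensor killed by $p$ would give a non-zero finite subgroup of $X'$ stable under $\diag(q,1)$. Such a subgroup is fixed by an open subgroup of $G$. By conjugation it is fixed by both unipotent subgroups, hence by $G^1$. So there is no such tensor, and $N(f')=0$ by Lemma \ref{lem:ff}.

Thus $W(\fm_K)$ kills the image of $f'$, which means that $U$ acts trivially on it. But $X'\otimes C_c^\infty(U)$ has no non-zero $U$-invariants.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:intro-main}(i)]
Let $\tau=\JL(\rho)/\JL(\rho)^\circ$. By Theorems \ref{thm:colmez}, \ref{thm:LT}(ii) and \ref{thm:typic}, the representations $\pi(-1)\odot\tau$ and $\Theta^0(\pi)$ are \'etale, and their images under $\V$ are isogenous as $\WQ\times D^\times$-modules. So they become isogenous as representations of $P\times D^\times$ after tensoring with $W(\fm_K)$. By Theorem \ref{thm:colmez} and Lemma \ref{lem:vanish}(iii), we get a $P\times D^\times$-equivariant isogeny
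\[f:\pi(-1)\odot\tau\longrightarrow\Theta^0(\pi).\]
By Theorem \ref{thm:weil}, the centre of $G$ acts on both sides by $\zeta\varepsilon^{-2}$. So $f$ is $B$-equivariant. Moreover $\Theta^0(\pi)^{G^1}\subset\Theta^0(\pi)^U\approx(\pi\odot\tau)^U\approx0$. By Lemma \ref{lem:borel}, some multiple $p^mf$ is $G$-equivariant. Now apply $\Hom(E/\cO,-)[1/p]$.
\end{proof}

\subsection{Duality}
Let $H$ be $G$ or $D^\times$, and let $\Lambda_H$ be the Iwasawa algebra over $\cO$ of a compact open subgroup. For a bounded complex $X$ of smooth representations with admissible cohomology, define $\bD X$ by
\begin{equation}\label{eq:adj}
\Hom(X',\bD X)=\Hom(X'\otimes^L_\cO X,\,E/\cO[5])
\end{equation}
in the derived category of smooth representations. By local duality, $H^{-j}(\bD X)^\vee=\mathrm E^j(X^\vee)$, where $\mathrm E^j=\Ext^j_{\Lambda_H}(-,\Lambda_H)$. On representations over $\F$, the functor $\bD$ is a shift of Kohlhaase's duality \cite{Ko}, \cite[Prop.~1.3]{HM}.

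\begin{lemma}\label{lem:dual}
There is an absolutely irreducible $\tilde\rho$ such that $\widetilde\Pi=\Pi(\tilde\rho)$ has central character $\zeta^{-1}$, and
\[\bD\pi\approx\tilde\pi[3],\qquad \bD\cS^1(\pi)\approx\cS^1(\tilde\pi)[3].\]
\end{lemma}

\begin{proof}
The reduction of $\Pi$ has finite length. Its constituents have Gelfand--Kirillov dimension $\leq1$, and their smooth duals have finite length \cite{Ko}. So the $\Lambda_G[1/p]$-module $\Pi^*$ has grade $3$. It has no non-zero finite-dimensional submodule, since $\Pi$ is irreducible, so it is Cohen--Macaulay. Thus $\bD\pi\approx\tilde\pi[3]$, where $\widetilde\Pi$ has finite length reduction and central character $\zeta^{-1}$. The module $\widetilde\Pi^*=\mathrm E^3(\Pi^*)$ is Cohen--Macaulay, and $\mathrm E^3(\widetilde\Pi^*)=\Pi^*$.

Enlarging $E$, choose an absolutely irreducible $\Pi_1\subset\widetilde\Pi$. Suppose it is a subquotient of a unitary principal series. Then $\RG_c(G^1,\pi_1\odot\pi)\approx0$ by Lemma \ref{lem:vanish}(ii). By \eqref{eq:PD} and \eqref{eq:adj} this gives $\Hom_G(\Pi_1,\widetilde\Pi)=0$, which is absurd. So $\Pi_1=\Pi(\tilde\rho)$ for some absolutely irreducible $\tilde\rho$, by the main theorem of \cite{Pa13}. In particular $\Pi_1^*$ is Cohen--Macaulay of grade $3$. The non-zero submodule $\mathrm E^3(\Pi_1^*)\subset\Pi^*$ is everything, so the kernel of $\widetilde\Pi^*\to\Pi_1^*$ has grade $>3$ and vanishes. Hence $\widetilde\Pi=\Pi_1$.

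Let $R\cS$ be the derived form of Scholze's functor. Cup product and the trace on $\bP^1$ give a pairing
\[R\cS(\bD X)\otimes^L_\cO R\cS(X)\to R\cS(E/\cO)[5]\to E/\cO[3],\]
hence a natural $D^\times$-equivariant map $R\cS(\bD X)[2]\to\bD R\cS(X)$. For admissible $X$ killed by $\varpi$, this is the Poincar\'e duality isomorphism of \cite[Thm.~1.2]{HM}. Taking $X=\pi[\varpi]$, we see that $\varpi$ is invertible on the cone of the map for $X=\pi$. That cone has torsion cohomology, so it is zero. The last claim now follows from Theorem \ref{thm:typic} for $\rho$ and $\tilde\rho$.
\end{proof}

\subsection{Injectivity}
Put $\Lambda_1=\cO[\![D^1]\!][1/p]$. For admissible unitary Banach space representations $\Sigma,\Sigma'$ of $D^\times$ with central character $\zeta$, the groups in Theorem \ref{thm:intro-main}(iii) are
\[\Ext^i(\Sigma',\Sigma):=\Ext^i_{\Lambda_1}(\Sigma^*,\Sigma'^*)^{D^\times/ZD^1}.\]
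For $i=0,1$ they are the usual groups of morphisms and of extensions with central character $\zeta$.

\begin{proof}[Proof of Theorem \ref{thm:intro-main}(ii) and (iii)]
The central character of $\JL(\rho)$ is $\zeta$, so we may assume $\det\rho'=\det\rho$. Put $\Pi'=\Pi(\rho')$. Let $M$, $M'$ and $\widetilde M$ be the duals of $\cS^1(\Pi)$, $\cS^1(\Pi')$ and $\cS^1(\widetilde\Pi)$. The subgroup $D^1\times(1+p\Z_p)$ is open in $D^\times$, and its second factor acts by a character. So Lemma \ref{lem:dual} gives $R\Hom_{\Lambda_1}(M,\Lambda_1)\cong\widetilde M[-2]$, compatibly with $D^\times$. Therefore
\[\Ext^i_{\Lambda_1}(M,M')\cong\Tor^{\Lambda_1}_{2-i}(\widetilde M,M')\cong H^{2-i}\big(D^1,\cS^1(\pi')\odot\cS^1(\tilde\pi)\big)^\vee[1/p].\]
Taking invariants, we obtain
\begin{equation}\label{eq:ext}
\Ext^i\big(\cS^1(\Pi'),\cS^1(\Pi)\big)\cong H^{2-i}\big(D^\times/Z,\cS^1(\pi')\odot\cS^1(\tilde\pi)\big)^\vee[1/p].
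\end{equation}

Assume that $\rho'\not\cong\tilde\rho\otimes\zeta$. Then some element of $\cO[\WQ]$ kills $\rho'(-1)$ and acts on $\tilde\rho(-1)\otimes\zeta$ as a power of $p$. By Theorem \ref{thm:typic}, the modules $\cE(\pi')$ and $\cE(\tilde\pi)\otimes\zeta$ are therefore disjoint. So Theorem \ref{thm:doubling} applies to the pair $(\pi',\tilde\pi)$, and its spectral sequence is concentrated in the row $b=0$. Hence \eqref{eq:ext} vanishes for $i\neq2$, and has dimension $4$ for $i=2$.

For $\rho'=\rho$ and $i=0$, the group \eqref{eq:ext} contains the identity of $\cS^1(\Pi)\neq0$. This forces $\tilde\rho\otimes\zeta\cong\rho$. So the previous paragraph applies to every $\rho'\not\cong\rho$. Since $\cS^1(\Pi)\cong\JL(\rho)^{\oplus2}$ and $\cS^1(\Pi')\cong\JL(\rho')^{\oplus2}$ as representations of $D^\times$, the theorem follows.
\end{proof}

\end{document}
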